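\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\newtheorem{corollaryL}{Corollary}
\renewcommand{\thecorollaryL}{\Alph{corollaryL}}
\newtheorem{question}{Open question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}
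\title{The optimal level of distribution for integers with digit restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A missing digits set of dimension $\alpha$ has about $X^\alpha$ elements up to $X$, so it cannot be equidistributed to most moduli beyond $X^\alpha$. We prove that this is the only obstruction when $\alpha\ge 0.999$: every prescribed residue class receives its expected share for almost all admissible moduli up to $X^{\alpha-\eps}$. No structure is required of the digits, and the result covers one missing digit in any base $g\ge200$. Earlier results stop at the Fourier $\ell^1$-dimension of the set, which for a general digit set is only known to be at least $\alpha/2$.

We reach the same exponent for all multiplicatively invariant sets of such dimension that come from sofic subshifts. The proof combines transition matrices for the carries with a real and a $g$-adic projection estimate.
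\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integer $g\ge2$ and a set $\cD\subseteq\{0,\dots,g-1\}$ with at least two elements. The \emph{missing digits set} $\cC=\cC_{g,\cD}$ consists of the non-negative integers all of whose base-$g$ digits lie in $\cD$. For $E\subseteq\mathbb N_0$ we write $E(X)=E\cap[0,X)$. Then $|\cC(X)|\asymp X^\alpha$ for large $X$, where $\alpha=\log|\cD|/\log g$. More generally, following Glasscock, Moreira and Richter \cite{GMR}, a set $A\subseteq\mathbb N_0$ is \emph{$\times g$-invariant} if it is closed under erasing the first digit and under erasing the last digit. Such a set has a mass dimension $\alpha=\lim\log|A(X)|/\log X$.

Let $\Delta$ be the greatest common divisor of the differences of elements of $\cD$. Saavedra-Araya \cite{SA} proved that, for a fixed $q$ coprime to $g$, the set $\cC$ is uniformly distributed modulo $q$ exactly when $\gcd(q,\Delta)=1$. Arithmetic applications need $q$ to grow with $X$, and their strength is governed by the following quantity.

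\begin{definition}
The set $\cC$ has \emph{level of distribution} $\vartheta$ if for every $\eps>0$, uniformly for integers $|b|\le X$,
\begin{equation}\label{eq:level}
\sum_{\substack{q\le X^{\vartheta-\eps}\\ \gcd(q,g\Delta)=1}}\Big|\,|\{n\in\cC(X):n\equiv b\bmod q\}|-\frac{|\cC(X)|}{q}\Big|=o(|\cC(X)|).
\end{equation}
\end{definition}

No level exceeds $\alpha$. Indeed, the numbers $n+1$ with $n\in\cC(X)$ have $X^{\alpha+o(1)}$ divisors in total. So for most $q\asymp X^{\alpha+\eps}$ the class $-1$ is empty, and these $q$ alone contribute $\gg|\cC(X)|$. The question is whether the level $\alpha$ is attained. It is a fixed-class analogue, for $\cC$, of the Elliott--Halberstam conjecture.

\subsection{History and context}

Erd\H os, Mauduit and S\'ark\"ozy \cite{EMS} proved equidistribution for individual moduli up to $\exp(c\sqrt{\log X})$. Konyagin \cite{Kon} and Dartyge and Mauduit \cite{DM1,DM2} reached a power of $X$ by averaging over the modulus. For one missing decimal digit, Maynard \cite{May1} obtained the exponent $50/77$. For one missing digit in a large base, his Fourier estimates \cite{May2} give $1-O(\log\log g/\log g)$, whereas $1-\alpha$ is about $1/(g\log g)$.

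These results bound the Fourier transform of $\cC$ in absolute value at Farey fractions. The level obtained in this way is the Fourier $\ell^1$-dimension of the set. It depends on the additive structure of $\cD$, and without such structure Parseval's identity guarantees only $\alpha/2$.

Two sharp results are known in neighbouring problems. Eberhard and Varj\'u \cite{EV} found the total variation mixing time of the Markov chain $x\mapsto gx+d \bmod q$, with $d$ a random digit, for almost all $q$. For $\alpha>1/2$ their theorem says that, for almost all admissible $q\le X^{\alpha-\eps}$, \emph{almost all} classes receive their share. It gives no information on a prescribed class, such as the class $0$ needed in a sieve. Spiegelhofer \cite{Sp} proved that the Thue--Morse sequence has level $1$, even with a maximum over the classes; see Toumi \cite{Tou} for other bases. He noted that the case of the class $0$ follows from a bilinear estimate of Martin, Mauduit and Rivat \cite{MMR}. These arguments concern dense sequences, and the small power that they save is absorbed by the sparsity of $\cC$. To our knowledge, the level $\alpha$ has not been established for any missing digits set with $\alpha<1$.

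\subsection{Overview of main results}

We prove that the level $\alpha$ is attained by every digit set of large dimension.

\begin{theoremL}\label{thmA}
Suppose that $\alpha=\log|\cD|/\log g\ge0.999$. Then $\cC$ has level of distribution $\alpha$. More precisely, for every $\eps>0$ there is $c>0$ such that, for large $X$ and all integers $|b|\le X$,
\[
\sum_{\substack{q\le X^{\alpha-\eps}\\ \gcd(q,g\Delta)=1}}\Big|\,|\{n\in\cC(X):n\equiv b\bmod q\}|-\frac{|\cC(X)|}{q}\Big|\ll|\cC(X)|\exp(-c\sqrt{\log X}).
\]
\end{theoremL}

The hypothesis holds for one missing digit whenever $g\ge200$. In a large base it allows all but a proportion $g^{-1/1000}$ of the digits to be removed arbitrarily.

\begin{corollaryL}\label{corA}
Under the hypothesis of Theorem \ref{thmA}:
\begin{enumerate}
\item For almost all $q$ coprime to $g\Delta$, the least positive multiple of $q$ in $\cC$ has size $q^{1/\alpha+o(1)}$.
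\item For $1/2<u<v<\alpha$, the proportion of $n\in\cC(X)$ whose largest prime factor lies in $(X^u,X^v]$ tends to $\log(v/u)$.
\end{enumerate}
\end{corollaryL}

Theorem \ref{thmA} comes from a general statement with a power saving. A set is \emph{automatic} if a finite automaton recognises the base-$g$ expansions of its elements. Let $c_d(n)=\sum_{a\bmod d}^*e(an/d)$ be the Ramanujan sum, where $e(t)=e^{2\pi it}$ and the star restricts to $\gcd(a,d)=1$. Recall that $1_{q\mid n}=q^{-1}\sum_{d\mid q}c_d(n)$.

\begin{theoremL}\label{thmB}
Let $A$ be $\times g$-invariant of mass dimension $\alpha\ge0.999$, and let $E\subseteq A$ be automatic. For every $\eps>0$ there is $\delta\in(0,1/8)$ such that, for large $X$ and all integers $|b|\le X$,
\[
\sum_{q\le X^{\alpha-\eps}}\Big|\sum_{n\in E(X)}\Big(1_{q\mid n-b}-\frac1q\sum_{\substack{d\mid q\\ d\le X^\delta}}c_d(n-b)\Big)\Big|\ll X^{\alpha-\delta/5}.
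\]
\end{theoremL}

Thus the distribution of $E$ modulo a typical $q\le X^{\alpha-\eps}$ is dictated by the small divisors of $q$. One may take $E=A$ whenever $A$ comes from a sofic subshift, and one may also impose a congruence on the sum of digits. These are the restrictions that \cite{SA} studies for a fixed modulus. The constant $0.999$ has not been optimised, but our argument does not reach the decimal system.

\subsection{Outline of the proof}

Put $\kappa=1-\alpha$. We must estimate bilinear sums over the pairs $(m,q)$ with $mq-b$ in the set, where $m\asymp M$, $q\asymp Q$ and $MQ$ is about $X$. In the critical range $M=X^{\kappa+\eps}$, each $q$ has only $X^\eps$ partners $m$. The Cauchy--Schwarz inequality leads to the number of $q$ for which both $mq-b$ and $m'q-b$ are in the set. We cannot hope to save much more than a factor $M$, so we cannot afford to discard the digit conditions, which would cost $X^{\kappa}$.

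In Section \ref{sec:matrices} we bound this count by a product of about $1/\kappa$ matrices that record the carries. Their row sums are a real projection of a product of two Cantor sets, and their column sums are a $g$-adic projection of the same product. The two slopes are the ratio $m/m'$ read in $\mathbb R$ and modulo a power of $g$, and they behave independently. We treat each by Kaufman's Fourier proof \cite{Kau} of Marstrand's projection theorem. This lowers the cost of the digit conditions from $X^\kappa$ to $M^{O(\kappa)}$.

In Section \ref{sec:windows} we use this to reduce the bilinear sum to a fourth moment on a window of digits. Localising to a window by differencing in both variables is an idea of Mauduit and Rivat \cite{MR1,MR2}, and the splitting by size of Fourier coefficients used next is the standard one for the Gowers $U^2$ norm. In Section \ref{sec:main} we replace the digit conditions in one window by a short sum of rational phases, and then enlarge the window one block at a time. The function that remains has a small Fourier $\ell^1$ norm, and Section \ref{sec:applications} treats it by the large sieve.

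\section{Preliminaries}

Implied constants may depend on $g$, $A$, $E$, $\eps$ and the integer $J$ introduced below. We write $\E$ for an average and $\|t\|$ for the distance from $t$ to $\Z$.

\subsection{Languages and weights}

Let $A$ be as in Theorem \ref{thmB} and put $\kappa=1-\alpha\le0.001$. By \cite[Proposition 3.10]{GMR}, there is a subshift of $\{0,\dots,g-1\}^{\mathbb N_0}$ of entropy $\alpha\log g$ such that $A$ is the set of values $w_0+w_1g+\cdots$ of the words $w$ in its language. For $K=g^i$, let $\cL_K\subseteq[0,K)$ be the set of values of the words of length $i$. The language is closed under taking subwords, so
\begin{equation}\label{eq:factor}
\cL_{K_1K_2}\subseteq\cL_{K_1}+K_1\cL_{K_2}.
\end{equation}

Let $N$ be a large power of $g$, and put $\Omega=\max_{K\le N}|\cL_K|K^{-\alpha}$, over powers $K$ of $g$. Then $\Omega=N^{o(1)}$, and $\Omega=1$ for a missing digits set. The symbol $\Xi$ denotes a factor $(\Omega\log N)^{O(1)}$, which may change from line to line. It bounds the number of divisors of $N$. In this section $K\le N$ is a power of $g$.

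\begin{lemma}\label{lem:count}
An interval of length $W\ge1$ contains $O(\Omega W^\alpha)$ elements of $\cL_K$. If $\ell\mid K$, a class modulo $\ell$ contains $O(\Omega(K/\ell)^\alpha)$ elements of $\cL_K$. If moreover $\gcd(m_1,m_2)=1$, then for every $c$,
\begin{equation}\label{eq:paircount}
|\{(u,u')\in\cL_K^2:m_2u-m_1u'\equiv c\bmod\ell\}|\ll\Omega^2K^{2\alpha}\ell^{-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:factor} with $K_1\asymp\min(W,K)$. For the second, take $K_1\le\ell<gK_1$ and note that $u$ is determined by its class and by $\lfloor u/K_1\rfloor$. For the third, put $\ell'=\gcd(m_2,\ell)$. The congruence fixes $u'$ modulo $\ell'$, and given $u'$ it fixes $u$ modulo $\ell/\ell'$.
\end{proof}

A function \emph{of size $K$} is a function on $\Z\cap[0,K)$. For such a function we put $\|v\|_2^2=\E|v|^2$ and $\wh v(\theta)=\E_yv(y)e(-\theta y)$. For $v_1,v_2$ of sizes $K_1,K_2$, define $(v_1\otimes v_2)(y_1+K_1y_2)=v_1(y_1)v_2(y_2)$. Its transform is $\wh v_1(\theta)\wh v_2(K_1\theta)$.

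A \emph{weight} of size $K$ is a function $w$ with $|w|\le K^\kappa1_{\cL_K}$. It satisfies $\E|w|\le\Omega$ and $\|w\|_2^2\le\Omega K^\kappa$.

\subsection{Fourier estimates}

Let $v$ have size $K$, and let the points $\theta_i$ be $1/W$-separated modulo $1$. We use the large sieve and its dual,
\begin{equation}\label{eq:LS}
\sum_i|\wh v(\theta_i)|^2\ll\Big(1+\frac WK\Big)\|v\|_2^2,\qquad
\E_{y<K}\Big|\sum_i\gamma_ie(\theta_iy)\Big|^2\ll\Big(1+\frac WK\Big)\sum_i|\gamma_i|^2.
\end{equation}
Gallagher's lemma, combined with Bernstein's inequality in $L^1$, gives
\begin{equation}\label{eq:Gal}
\sum_i|\wh v(\theta_i)|\ll(W+K)\int_0^1|\wh v|.
\end{equation}
If $|\theta-a/d|\le d^{-2}$ with $\gcd(a,d)=1$, then
\begin{equation}\label{eq:Vin}
\E_{|r|<R}\min\Big(1,\frac1{S\|\theta r\|}\Big)\ll\Big(\frac1d+\frac1R+\frac1S+\frac d{RS}\Big)\log2d.
\end{equation}
See \cite{IK,Mon} for these classical facts.

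\begin{lemma}\label{lem:energy}
For a weight $w$ of size $K$ we have $\sum_i|\wh w(\theta_i)|^2\ll\Xi W^\kappa(1+W/K)$. For $1\le W\le K$ we also have $K\int_{|\theta|\le W/K}|\wh w|^2\ll\Xi W^\kappa$.
\end{lemma}

\begin{proof}
For $W\ge K$ the first bound is \eqref{eq:LS}. Otherwise we may round $W$ up to a power of $g$, and cut $[0,K)$ into intervals of length $W$. At most $\Omega(K/W)^\alpha$ of them meet $\cL_K$, and on each of these $\sum|w|^2\le\Omega K^{2\kappa}W^\alpha$. Apply \eqref{eq:LS} to each piece and then Minkowski's inequality.

Majorising by a Fej\'er kernel, the second expression is
\[
\ll WK^{-2}\sum_{u,u'}|w(u)w(u')|(1+|u-u'|W/K)^{-2}.
\]
By Lemma \ref{lem:count} this is $\ll\Omega^2W^\kappa$.
\end{proof}

For $v$ of size $N$, put $\fS(v,Z)=\sum_{Z<d\le2Z}d^{-1}\sum_{a\bmod d}^*|\wh v(a/d)|$.

\begin{lemma}\label{lem:two}
Let $v=v_1\otimes v_2$, where both sizes are powers of $g$ and are at least $K$. For $1\le Z\le K$,
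\[
\fS(v,Z)\ll\Xi\|v\|_2\big(Z^{-1/2}+(Z/K)^{1/2}\big).
\]
If $v_1$ and $v_2$ are weights, then $\|v\|_2$ may be replaced by $Z^{2\kappa}$.
\end{lemma}

\begin{proof}
Let $K_1$ be the size of $v_1$ and fix $\ell=\gcd(d,K_1)$. The fractions $K_1a/d$ have denominator at most $2Z/\ell$, and each occurs at most $\ell$ times. By Cauchy--Schwarz and \eqref{eq:LS}, this $\ell$ contributes
\[
\ll Z^{-1}\|v_1\|_2\|v_2\|_2\,(1+Z^2/K)^{1/2}\big(\ell+Z^2/(\ell K)\big)^{1/2}.
\]
The last bracket is $O(Z)$. For weights, use Lemma \ref{lem:energy} in place of \eqref{eq:LS}.
\end{proof}

\subsection{Product weights}

From now on $N=G^J$ and $G=g^j$. The integer $J$ is fixed and sufficiently large in terms of $\eps$, and $j\to\infty$. We write $F\lesssim F'$ if $|F|\le G^CF'$ for large $N$, with an \emph{absolute} constant $C$. We write $F\approx F'$ if this holds in both directions. The symbol $\lesssim$ absorbs $\Xi$ and the divisor function of any number of size $N^{O(1)}$. As $J$ is large, $G^C$ is smaller than each of the fixed powers of $N^\eps$ that occur below.

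A \emph{product weight} is a nonzero weight $w=w_0\otimes\dots\otimes w_{J-1}$ of size $N$, where each $w_i$ has size $G$ and $|w_i|\le G^\kappa$. For powers $Y<Y'\le N$ of $G$, let $w[Y,Y')$ be the product of the $w_i$ with $Y\le G^i<Y'$. By \eqref{eq:factor} it is a weight of size $Y'/Y$.

\section{Construction of transition matrices}\label{sec:matrices}

Let $\cP(B)$ be the set of coprime pairs of positive integers $(m_1,m_2)$ with $B<\max(m_1,m_2)\le2B$ and $1/4\le m_1/m_2\le4$. For a power $V\le N$ of $g$, define
\[
\rho_V=\max_{o\in\Z}|\{(x,x')\in\cL_V^2:m_2x-m_1x'=o\}|,\qquad U=BV^{2\kappa-1}\rho_V.
\]
A line of this slope has about $V/B$ integer points in $[0,V)^2$. So $U$ compares the count with what one expects for a random set. The trivial bound is $U\le\Omega BV^\kappa$.

\begin{proposition}\label{prop:U}
Let $B\ge G$ and $B^{5/2}\le V\le N$. There is a function $z:\cP(B)\to[0,1]$ such that
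\[
U\ll\Xi B^{4\kappa}V^{\kappa z},\qquad
|\{z\ge z_0\}|\ll\Xi B^{2+4\kappa-2(1-2\kappa)z_0}\quad(0\le z_0\le1).
\]
\end{proposition}

\subsection{The matrices}

Let $K$ be the least power of $g$ with $K\ge8B$, and put $\nu=K^\kappa1_{\cL_K}$. For $0\le o<K$ and integers $|s|,|s'|\le2B+1$, define
\[
T_o(s',s)=|\{(u,u')\in\cL_K^2:s+m_2u-m_1u'-o=Ks'\}|.
\]
The entries are $O(1)$, because two solutions differ by a multiple of $(m_1,m_2)$. Each pair $(u,u')$ is counted at most once in a given row or column. By Lemma \ref{lem:count}, every row sum and every column sum is $O(\Xi K^\alpha)$. The expected size of these sums is $K^{1-2\kappa}$.

Below, $y$ runs over $\{1,g,\dots,K\}$.

\subsection{Column sums}

For $c\in\Z/K\Z$, let $p(c)$ be $K^{2\kappa-1}$ times the number of $(u,u')\in\cL_K^2$ with $m_2u-m_1u'\equiv c$. Column $s$ of $T_o$ has sum at most $K^{1-2\kappa}p(o-s)$, and distinct columns give distinct classes $o-s$. We have $|\wh p(a/K)|=|\wh\nu(m_2a/K)\wh\nu(m_1a/K)|$.

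Write $p=p^{\le y}+p^{>y}$ according to the reduced denominator $\ell$ of the frequency. By \eqref{eq:paircount}, the average of $p$ on a class modulo $\ell$ is $O(\Xi\ell^\kappa)$. M\"obius inversion then gives $|p^{\le y}|\ll\Xi y^\kappa$.

The norm $\|p^{>y}\|_2$ depends only on the point $[m_1:m_2]$ of the projective line $\mathbb P^1(\Z/K\Z)$, which has $\asymp K$ points. For $\ell\mid K$, the reduction of a uniform point is uniform on $\mathbb P^1(\Z/\ell\Z)$, which has at least $\ell$ points. Each element of order $\ell$ in $(\Z/\ell\Z)^2$ lies on exactly one of the corresponding lines. By Lemma \ref{lem:energy},
\[
\E_{\mathbb P^1}\|p^{>y}\|_2^2\le\sum_{\ell\mid K,\ \ell>y}\frac1\ell\Big(\sum_{a\bmod\ell}|\wh\nu(a/\ell)|^2\Big)^2\ll\Xi y^{2\kappa-1}.
\]
Let $y_2$ be the least $y$ with $\|p^{>y}\|_2^2\le K^{-2\kappa}$. It exists because $p^{>K}=0$. By Markov's inequality,
\begin{equation}\label{eq:y2}
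y_2\ge y\text{ at only }O(\Xi K^{1+2\kappa}y^{2\kappa-1})\text{ points of }\mathbb P^1(\Z/K\Z).
\end{equation}

Choose $\Theta_2=\Xi y_2^\kappa\ge1$ bounding $|p^{\le y_2}|$. Wherever $p>2\Theta_2$ we have $p\le2|p^{>y_2}|^2$. Hence the columns of $T_o$ with sum exceeding $2\Theta_2K^{1-2\kappa}$ have total sum $O(K^{2-4\kappa})$.

\subsection{Row sums}

Suppose $|\tau-m_1/m_2|\le1/K$. A pair counted in row $s'$ satisfies $|u-\tau u'-Ks'/m_2|\le C_0$ for a constant $C_0=C_0(g)$. Fix a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-C_0-1,C_0+1]$, whose Fourier transform is supported in $[-1/8,1/8]$. For $t\in\mathbb R$ put
\[
p_\tau(t)=K^{-1}\sum_{u,u'}\nu(u)\nu(u')\chi(u-\tau u'-t).
\]
The sum of row $s'$ is at most $K^{1-2\kappa}p_\tau(t)$ for every $t$ in the unit interval centred at $Ks'/m_2$. These intervals are disjoint.

Write $p_\tau=p_\tau^{\le y}+p_\tau^{>y}$, using a smooth frequency cutoff equal to $1$ on $|\xi|\le y/K$ and supported in $|\xi|\le2y/K$. By Lemma \ref{lem:count}, the average of $p_\tau$ on any interval of length $K/y$ is $O(\Xi y^\kappa)$. Hence $|p_\tau^{\le y}|\ll\Xi y^\kappa$. By Plancherel's theorem,
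\[
\frac1K\int|p_\tau^{>y}|^2\ll K\int_{y/K\le|\xi|\le1/8}|\wh\nu(\xi)|^2|\wh\nu(\tau\xi)|^2\,d\xi.
\]
Lemma \ref{lem:energy} gives $\int_{1/8}^8|\wh\nu(\tau\xi)|^2d\tau\ll\Xi(K|\xi|)^{\kappa-1}$ in this range. A second application, on dyadic ranges of $\xi$, shows that the integral of the left side over $\tau\in[1/8,8]$ is $O(\Xi y^{2\kappa-1})$.

Let $y_1(\tau)$ be the least $y$ with $K^{-1}\int|p_\tau^{>y}|^2\le K^{-2\kappa}$. Cut $[1/8,8]$ into equal intervals of length between $1/(2K)$ and $1/K$. Let $y_1$ be the minimum of $y_1(\tau)$ on the interval containing $m_1/m_2$. By Markov's inequality,
\begin{equation}\label{eq:y1}
y_1\ge y\text{ on only }O(\Xi K^{1+2\kappa}y^{2\kappa-1})\text{ of these intervals}.
\end{equation}
As for the columns, there is $\Theta_1=\Xi y_1^\kappa\ge1$ such that the rows with sum exceeding $2\Theta_1K^{1-2\kappa}$ have total sum $O(K^{2-4\kappa})$.

\subsection{Proof of Proposition \ref{prop:U}}

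The entries of $T_o$ are $O(1)$, so its exceptional rows and columns have Hilbert--Schmidt norm $O(K^{1-2\kappa})$. Schur's test applies to the rest of the matrix. Uniformly in $o$, the operator norm therefore satisfies
\begin{equation}\label{eq:norm}
\|T_o\|\ll\Xi K^{1-2\kappa}(y_1y_2)^{\kappa/2}.
\end{equation}

Write $V=K^kK_1$ with $1\le K_1<K$, so that $2\le k\le J$. If $m_2x-m_1x'=o$, then $\lfloor x/K^k\rfloor$ determines $\lfloor x'/K^k\rfloor$ up to $O(1)$ choices. Hence $\rho_V\ll\Omega K_1^\alpha\rho_{K^k}$.

To bound $\rho_{K^k}$, write $o=\sum_{i<k}o_iK^i+o_kK^k$ with $0\le o_i<K$ for $i<k$, and solve the equation in base $K$. The carries
\[
s_i=K^{-i}\big(m_2(x\bmod K^i)-m_1(x'\bmod K^i)-(o\bmod K^i)\big)
\]
are integers with $|s_i|\le2B+1$, $s_0=0$ and $s_k=o_k$. By \eqref{eq:factor}, the number of solutions is at most an entry of $T_{o_{k-1}}\cdots T_{o_0}$. A row or column of $T_o$ has Euclidean norm $O(\Xi K^{\alpha/2})$. Applying \eqref{eq:norm} to the $k-2$ inner factors gives
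\[
\rho_{K^k}\ll\Xi K^{\alpha+(k-2)(1-2\kappa)}(y_1y_2)^{\kappa k/2}.
\]
Define $z$ by $y_1y_2=K^{2z}$. Then $U\ll\Xi K_1^\kappa K^{3\kappa}V^{\kappa z}$, which is the first assertion.

Finally, suppose that $(m_1,m_2)$ and $(m_1',m_2')$ have slopes in the same interval and define the same point of $\mathbb P^1(\Z/K\Z)$. Their determinant is $O(K)$ and divisible by $K$, so it takes $O(1)$ values. It determines $(m_1',m_2')$ up to multiples of $(m_1,m_2)$. Thus an interval and a projective point correspond to $O(1)$ pairs in $\cP(B)$. Multiplying \eqref{eq:y2} and \eqref{eq:y1}, and summing over the possible values of $y_1$ and $y_2$, gives the second assertion.\qed

\section{From bilinear sums to windows of digits}\label{sec:windows}

Throughout Sections \ref{sec:windows} and \ref{sec:main}, we fix an integer $b$ and real numbers $M,Q$ with
\begin{equation}\label{eq:setting}
N\le b\le2GN,\qquad M=\frac b{2Q},\qquad N^{\kappa+\eps}\le M\le N^{0.505}.
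\end{equation}
Thus $MQ\approx N$. For $F$ of size $N$, extended by zero, and any coefficients $|\beta_m|,|\gamma_q|\le1$, put
\[
\cB(F)=\sum_{M<m<4M}\ \sum_{Q\le q<2Q}\beta_m\gamma_qF(mq-b).
\]
The range of $m$ includes every $m$ for which $mq-b\in[0,N)$.

Call an integer $n$ \emph{good} if $\gcd(n,G)<2^j$. This depends only on $n$ modulo $G$. It holds for all $n$ coprime to $g$, and it passes to divisors. It implies $\gcd(n,K)<G$ for every power $K$ of $g$. We say that $F$ has \emph{good support} if $x+b$ is good whenever $F(x)\ne0$. In that case only good $m$ contribute to $\cB(F)$.

\subsection{A local norm}

Let $M_0$ and $Q_0$ be the least powers of $G$ exceeding $4M$ and $2Q$ respectively. Let $\cM$ be the set of good $m\in[0,M_0)$. For a power $H$ of $G$ with $M_0\le H\le N$, put $R=H/M_0$ and $\cI=[0,\min(H,Q_0))$. Partition $\cI$ into intervals $I$ of length $R$. For $f$ of size $H$, extended periodically, define
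\[
\|f\|_\square^4=\E_I\,\E_{q,q'\in I}\Big|\E_{m\in\cM}f(mq-b)\overline{f(mq'-b)}\Big|^2.
\]
This is an average of fourth powers of Schatten $4$-norms, so $\|\cdot\|_\square$ obeys the triangle inequality.

\begin{proposition}\label{prop:reduce}
Let $F=f\otimes v$ have good support, where $f$ has size $H$ and $v$ is a weight of size $V=N/H$. If $\|f\|_2^2\lesssim\min(H^\kappa,M^{0.0011})$, then
\[
N^{-1}\cB(F)\lesssim N^{-\eps/2}+M^{-0.0004}+M^{0.0056}\|f\|_\square.
\]
\end{proposition}

\begin{proof}
By Cauchy--Schwarz, $|\cB(F)|^2\ll Q\sum_{m,m'}|C(m,m')|$, where $m,m'\in(M,4M)$ are good and
\[
C(m,m')=\sum_{0\le q<Q_0}F(mq-b)\overline{F(m'q-b)}.
\]
Let $\Phi_I(m,m')$ be the maximum of $R^{-1}|\sum_{q\in I'}f(mq-b)\overline{f(m'q-b)}|$ over subintervals $I'\subseteq I$. Expanding $1_{I'}$ in characters modulo $R$ replaces it by phases $e(hq/R)$ with coefficients $O(1/(1+|h|))$. For fixed $h$, the mean square of the resulting sum is
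\[
\E_I\E_{q,q'\in I}\,e\big(h(q-q')/R\big)\Big|\E_{m\in\cM}f(mq-b)\overline{f(mq'-b)}\Big|^2\le\|f\|_\square^4.
\]
Therefore
\begin{equation}\label{eq:Phi}
\E_{m,m'\in\cM}\E_I\Phi_I^2\lesssim\|f\|_\square^4.
\end{equation}
Since $mR<H$, each $I$ splits into at most three intervals on which $\lfloor(mq-b)/H\rfloor$ and $\lfloor(m'q-b)/H\rfloor$ are constant. If $V\le M^3$, we bound $|v|$ by $V^\kappa$ and get $C(m,m')\lesssim M^{0.006}Q\,\E_I\Phi_I$. The result then follows from \eqref{eq:Phi}.

Suppose now that $V>M^3$, so that $\cI=[0,H)$. Write $(m,m')=(dm_1,dm_2)$ with $(m_1,m_2)\in\cP(B)$ and $B$ dyadic. Call the pair \emph{exceptional} if $B\le M^{0.99}$ or $z(m_1,m_2)>0.01$. We split the values of $z$ into ranges of length $1/\log N$. By Proposition \ref{prop:U}, for $B\ge G$ each range contains $\lesssim B^{2.004-1.996z}$ pairs, and these have $U\lesssim B^{0.004}V^{\kappa z}$. Note also that $V^\kappa\le M$.

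\emph{Exceptional pairs.} Put $y=dq$ and split $y$ into classes modulo $H$. On each class, the pair of arguments of $v$ runs through distinct points of a line $m_2x-m_1x'=o$. The divisor bound and $\gcd(m_i,H)<G$ give
\[
\sum_d|C(dm_1,dm_2)|\lesssim V^{2\kappa}\rho_V\sum_{y\bmod H}|f(m_1y-b)f(m_2y-b)|\lesssim\frac NBU\|f\|_2^2.
\]
So the pair $(m_1,m_2)$ contributes $\lesssim U\|f\|_2^2/(MB)$ to $|\cB(F)/N|^2$. By the trivial bound on $U$, those with $B<G$ contribute $\lesssim N^\kappa/M\le N^{-\eps}$ in total. For $B\ge G$, a range of $z$ contributes
\[
\lesssim\|f\|_2^2\,M^{-1}B^{1.008-1.996z}V^{\kappa z}.
\]
The logarithm of this is linear in $z$, so it suffices to check three cases.
\begin{itemize}
\item For $z=1$ it is $\lesssim H^\kappa V^\kappa/M\le N^{-\eps}$.
\item For $z=0.01$ and $B\le4M$ it is $\lesssim M^{0.0011-1+0.98804+0.01}\le M^{-0.0008}$.
\item For $z=0$ and $B\le M^{0.99}$ it is $\lesssim M^{0.0011-1+0.99792}\le M^{-0.0008}$.
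\end{itemize}

\emph{The remaining pairs.} Write $q=q_1+Hq_2$ with $q_1\in I$, and split $I$ as above. Summing the factors $|v|$ over $q_2$ gives at most $V^{2\kappa}\rho_V$. Hence
\[
C(m,m')\ll V^{2\kappa}\rho_VH\,\E_I\Phi_I\lesssim Q\,\frac{MU}B\,\E_I\Phi_I.
\]
Each $(m_1,m_2)$ arises from $O(M/B)$ pairs $(m,m')$. Since $B>M^{0.99}$ and $z\le0.01$,
\[
M^{-2}\sum_{m,m'}\Big(\frac{MU}B\Big)^2\lesssim\max_{B,z}M^{1+2z}B^{-0.988-1.996z}\le M^{0.0224}.
\]
By Cauchy--Schwarz and \eqref{eq:Phi}, these pairs contribute $\lesssim M^{0.0112}\|f\|_\square^2$ to $|\cB(F)/N|^2$.
\end{proof}

\subsection{Estimates on a window}

Choose powers $L$, $H_0$, $P$ of $G$ and real numbers $D$, $\lambda$ with
\begin{equation}\label{eq:param}
L\approx M^{0.75},\quad H_0\approx M^{1.09},\quad P\approx M^{0.11},\quad D=M^{0.09},\quad\lambda=M^{-0.015}.
\end{equation}
Put $S=M_0/L\approx M^{0.25}$. For $H\ge H_0$, put $K=H/L=RS$; we have $R\gtrsim D$.

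Let $f=v\otimes h$, where $v$ is a weight of size $L$ and $h$ has size $K$, extended periodically. Write $m=m_0+sL$ with $0\le m_0<L$ and $0\le s<S$, and write $q'=q+r$. The factors $v$ do not depend on $s$. Bounding them by $L^\kappa$ gives
\begin{equation}\label{eq:Q}
\|f\|_\square^4\ll M^{0.003}G\,\cQ(h),\qquad
\cQ(h)=\E_{m_0}\E_{q\in\cI}\E_{|r|<R}\Big|\E_sh(y+sq)\overline{h(y'+s(q+r))}\Big|^2.
\end{equation}
Here $m_0$ runs over the good residues modulo $L$, and
\[
y=\lfloor(m_0q-b)/L\rfloor,\qquad y'=\lfloor(m_0(q+r)-b)/L\rfloor.
\]

Call $\xi\in\Z/K\Z$ \emph{major} if $\xi/K$ is within $D/K$ of a fraction of denominator at most $D$, and \emph{minor} otherwise.

\begin{lemma}\label{lem:first}
Let $H=H_0$. Then
\begin{equation}\label{eq:U2}
\cQ(h)\lesssim\|h\|_2^2\max_\xi|\wh h(\xi/K)|^2+\|h\|_\infty^4/D.
\end{equation}
If $h(y)=e(\xi y/K)$ with $\xi$ minor, then $\cQ(h)\lesssim1/D$.
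\end{lemma}

\begin{proof}
For the second claim, $\cQ(h)=\E_r|\E_se(\xi rs/K)|^2$. Dirichlet's theorem gives a reduced fraction $a/d$ with $d\le K/D$ and $|\xi/K-a/d|\le D/(dK)$. As $\xi$ is minor, $d>D$, and \eqref{eq:Vin} applies.

For \eqref{eq:U2}, note that $K\approx M^{0.34}$, so $K^2$ divides both $L$ and $|\cI|$. By positivity we may let $m_0$ run over all of $[0,L)$, which we cut into intervals $\mathcal U$ of length $L/R$.

We claim that, for $m_0\in\mathcal U$ and $q\in\cI$ chosen uniformly, the pair $(y,q)$ takes any given value in $(\Z/K\Z)^2$ with probability $\lesssim K^{-2}$. It suffices to treat $q$ in an interval of length $K^2$. Fix $q$ modulo $K$. For each $m_0$, the number of such $q$ giving a prescribed $y$ modulo $K$ is at most the number of $|i|<K$ with $\|m_0i/L\|<1/K$. The number of these pairs $(m_0,i)$ is
\[
\ll\frac LR+\sum_{1\le i<K}\Big(\frac iR+1\Big)\Big(\frac L{Ki}+1\Big)\lesssim\frac LR,
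\]
because $K^2\le L$. This proves the claim.

Put $\partial_nh(y)=h(y)\overline{h(y+n)}$. For fixed $\mathcal U$ and $r$, the difference $k=y'-y$ takes $O(1)$ values, all equal to $m_0r/L+O(1)$. For each of them, the claim lets us replace $(y,q)$ by a uniform element of $(\Z/K\Z)^2$. Write $h_s=\partial_{k+sr}h$, and let $\operatorname{ord}\zeta$ be the order of $\zeta\in\Z/K\Z$. Then
\[
\E_{y,q}|\E_sh_s(y+sq)|^2=\E_{s,s'}\sum_{\zeta:\ \operatorname{ord}\zeta\mid s-s'}\wh h_s(\zeta/K)\overline{\wh h_{s'}(\zeta/K)}\le\E_s\psi(k+sr),
\]
where
\[
\psi(n)=\sum_\zeta\Big(\frac1{\operatorname{ord}\zeta}+\frac1S\Big)|\wh{\partial_nh}(\zeta/K)|^2.
\]

Now $k+sr=mr/L+O(1)$. By the divisor bound, for each $n$ modulo $K$ there are $\lesssim L$ pairs $(m,r)$ with $mr\ne0$ and $mr/L\equiv n+O(1)$. There are $\asymp LK$ pairs $(m,r)$ in all, and a proportion $O(1/R)$ of them have $mr=0$. Hence
\[
\cQ(h)\lesssim\E_{n\bmod K}\psi(n)+R^{-1}\max\psi.
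\]
By Parseval's identity, $\max\psi\le2\|h\|_\infty^4$ and $\E_n|\wh{\partial_nh}(\zeta/K)|^2\le\sum_\xi|\wh h(\xi/K)|^4$. Since $\sum_\zeta1/\operatorname{ord}\zeta\lesssim1$, we obtain $\E_n\psi(n)\lesssim\sum_\xi|\wh h(\xi/K)|^4+\|h\|_2^4/S$. This gives \eqref{eq:U2}.
\end{proof}

\begin{lemma}\label{lem:next}
Let $H_0\le H\le Q_0$, and let $\theta$ be a fraction of denominator $d\le D$. Let $\phi:[0,1)\to\mathbb C$ be constant on the intervals $[i/GP,(i+1)/GP)$ and have mean zero on the intervals $[i/P,(i+1)/P)$. Suppose that $|\phi|\le1$. Then $h(y)=e(\theta y)\phi(y/K)$, for $0\le y<K$, satisfies $\cQ(h)\lesssim1/D$.
\end{lemma}

\begin{proof}
Extend $\phi$ to $\mathbb R$ by $\phi(t+1)=e(-\theta K)\phi(t)$, so that the formula for $h$ holds on $\Z$. Since $GP\mid K$, we have $\phi(\lfloor x/L\rfloor/K)=\phi(x/H)$. Up to a unimodular factor independent of $s$, the summand in \eqref{eq:Q} is
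\[
e(-\theta sr)\,\Pi_m\big((mq-b)/H\big),\qquad \Pi_m(t)=\phi(t)\overline{\phi(t+mr/H)}.
\]
The function $\Pi_m$ has period $1$ and variation $\lesssim P$ on a period. Its mean is $\sigma(mr/H)$, where $\sigma(u)=\int_0^1\phi(t)\overline{\phi(t+u)}\,dt$. We treat the mean and $\Pi_m^0=\Pi_m-\sigma(mr/H)$ separately.

The function $\sigma$ has Lipschitz constant $\lesssim P$. By the mean zero hypothesis, its integral over any interval is $O(1/P)$. Let $r\ne0$. On a class of $s$ modulo $d$, the phase $e(-\theta sr)$ is constant and $mr/H$ runs over a progression of step $d|r|/K$. Comparing with the integral gives
\[
\E_se(-\theta sr)\sigma(mr/H)\lesssim\frac R{P|r|}+\frac{DP}S.
\]
This average is also at most $1$. So its mean square over $r$ is $\lesssim1/P+1/R+(DP/S)^2\lesssim1/D$.

For the other part, expand the square. The terms $s=s'$ give $O(1/S)$. For $s\ne s'$, the arguments of $\Pi^0_m$ and $\Pi^0_{m'}$ differ by $(s'-s)q/K$. Recall that $\cI=[0,H)$. With $q$ fixed modulo $K$, the first argument is uniform on a coset of a subgroup of $\mathbb R/\Z$ of order $L/\gcd(m,L)\ge L/G$. The average of the product therefore differs by $\lesssim P/L$ from $\sigma'((s'-s)q/K)$, where
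\[
\sigma'(u)=\int_0^1\Pi_m^0(t)\overline{\Pi_{m'}^0(t+u)}\,dt.
\]
This function has mean zero and Lipschitz constant $\lesssim P$. Its average over $q$ modulo $K$ is thus $\lesssim P\gcd(s-s',K)/K$, and the mean of this gcd over $s\ne s'$ is $\lesssim1$. Altogether this part is $\lesssim1/S+P/L+P/K\lesssim1/D$.
\end{proof}

\section{From windows to the whole expansion}\label{sec:main}

Let $w$ be a product weight with good support. Put
\[
Y_0=H_0/P,\qquad K_0=Y_0/L\approx M^{0.23},\qquad\Lambda=M^{0.0155}.
\]
For a power $Y\ge Y_0$ of $G$, write $\omega_Y=w[L,Y)$. Let $\Gamma$ be the set of fractions $\theta$ modulo $1$ with denominator at most $D$ and $|\wh\omega_{Y_0}(\theta)|\ge\lambda$. Define
\[
\Psi_Y(y)=\sum_{\theta\in\Gamma}\wh\omega_Y(\theta)e(\theta y)\quad(0\le y<Y/L),\qquad w^{(Y)}=w[1,L)\otimes\Psi_Y\otimes w[Y,N).
\]
Each $w^{(Y)}$ has good support, because its lowest block is that of $w$.

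We have $|\wh\omega_Y|\le\Omega|\wh\omega_{Y_0}|$ and $K_0\ge D^2$. Both parts of \eqref{eq:LS} then give
\begin{equation}\label{eq:Psi}
\|\Psi_Y\|_2^2\ll\sum_{\theta\in\Gamma}|\wh\omega_Y(\theta)|^2\lesssim K_0^\kappa,\qquad P^\kappa\sum_{\theta\in\Gamma}|\wh\omega_Y(\theta)|\lesssim\frac{(PK_0)^\kappa}\lambda\lesssim\Lambda.
\end{equation}
A fraction $\theta$ of denominator at most $d\le D$ is at distance at least $1/(dD)$ from the other elements of $\Gamma$. Summing geometric series, we get
\begin{equation}\label{eq:Psihat}
\wh\Psi_Y(\theta)-\wh\omega_Y(\theta)1_\Gamma(\theta)\lesssim\Lambda dD/K_0\lesssim dM^{-0.124}.
\end{equation}

The next theorem is our main technical result. Its range $M\ge N^{\kappa+\eps}$ is what produces the optimal level.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:setting}. There is a power $Y$ of $G$ with $Y_0\le Y<N$ and $N/Y\lesssim M^{1.11}$ such that, for all coefficients $|\beta_m|,|\gamma_q|\le1$,
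\[
\cB(w-w^{(Y)})\lesssim N^{1-\eps/2500}.
\]
\end{theorem}

\begin{proof}
Start with $Y=Y_0$, and replace $Y$ by $GY$ as long as $GYP\le Q_0$. This stops after at most $J$ steps, with $N/Y\lesssim MP$. It suffices to bound $\cB$ on $w-w^{(Y_0)}$ and on each difference $w^{(Y)}-w^{(GY)}$.

Each of these has the form $f\otimes w[H,N)$ with $f=w[1,L)\otimes h$. In the first case $H=H_0$, and in the second $H=GYP$. By \eqref{eq:Psi} and the formulas for $h$ below, $\|f\|_2^2\lesssim H_0^\kappa$, so Proposition \ref{prop:reduce} applies. We will show that
\begin{equation}\label{eq:goal}
\|f\|_\square^4\lesssim M^{-0.025}.
\end{equation}
The proposition then gives a saving of $N^{-\eps/2}+M^{-0.0004}\ll N^{-\eps/2500}$, as required.

\emph{The first window.} Here $K=K_0P\approx M^{0.34}$ and
\[
h=h_0\otimes w[Y_0,H_0),\qquad h_0=\omega_{Y_0}-\Psi_{Y_0}.
\]
By \eqref{eq:Psi}, $\|h\|_2^2\lesssim K^\kappa$ and $\|h\|_\infty\lesssim\Lambda$. By \eqref{eq:Psihat} and the definition of $\Gamma$, we have $\wh h_0(\theta)\lesssim\lambda$ at every fraction of denominator at most $D$. Moving $\theta$ by at most $D/K$ changes $\wh h_0(\theta)$ by $O(\|h_0\|_2D/P)$, which is $\lesssim\lambda$. Therefore $\wh h(\xi/K)\lesssim\lambda$ for all major $\xi$.

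Let $h_1$ be the part of the Fourier expansion of $h$ with $\xi$ minor and $|\wh h(\xi/K)|>\lambda$, and let $h_2=h-h_1$. The absolute values of the coefficients of $h_1$ sum to at most $\|h\|_2^2/\lambda\lesssim\Lambda$. All coefficients of $h_2$ are $\lesssim\lambda$, and also $\|h_2\|_2\le\|h\|_2$ and $\|h_2\|_\infty\lesssim\Lambda$. Apply the triangle inequality, \eqref{eq:Q} and Lemma \ref{lem:first} to $h_2$ and to each character in $h_1$. This gives
\[
\|f\|_\square^4\lesssim M^{0.003}\big(\lambda^2K^\kappa+\Lambda^4/D\big)\lesssim M^{-0.025}.
\]

\emph{Adding a block.} Put $K'=Y/L$ and $v=w[Y,GY)$, so that $\wh\omega_{GY}(\theta)=\wh\omega_Y(\theta)\wh v(K'\theta)$. Here
\[
h=(\Psi_Y\otimes v-\Psi_{GY})\otimes w[GY,H).
\]
Write $y=y_1+K'y_2+K'Gy_3$ with $0\le y_1<K'$, $0\le y_2<G$ and $0\le y_3<P$. Then
\[
h(y)=\sum_{\theta\in\Gamma}\wh\omega_Y(\theta)e(\theta y)\Big(v(y_2)e(-\theta K'y_2)-\wh v(K'\theta)\Big)\,w[GY,H)(y_3)\,e(-\theta K'Gy_3).
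\]
The bracket has mean zero in $y_2$. So the factor following $e(\theta y)$ is a multiple, of size $\lesssim P^\kappa$, of a function $\phi(y/K)$ as in Lemma \ref{lem:next}. The triangle inequality, \eqref{eq:Q} and \eqref{eq:Psi} give $\|f\|_\square^4\lesssim M^{0.003}\Lambda^4/D=M^{-0.025}$. This proves \eqref{eq:goal}.
\end{proof}

\section{Applications to the distribution in residue classes}\label{sec:applications}

\subsection{Product weights}

\begin{proposition}\label{prop:typeI}
Let $N\le b\le2GN$, and let $w$ be a product weight with good support. If $1\le Q\le N^{\alpha-\eps}/2$ and $1\le D_0\le G$, then
\[
\sum_{Q\le q<2Q}\Big|\sum_xw(x)\Big(1_{q\mid x+b}-\frac1q\sum_{d\mid q,\ d\le D_0}c_d(x+b)\Big)\Big|\ll\Xi ND_0^{-1/4}.
\]
\end{proposition}

\begin{proof}
For any $v$ of size $N$,
\begin{equation}\label{eq:expand}
\sum_xv(x)1_{q\mid x+b}=\frac Nq\sum_{d\mid q}\ \sideset{}{^*}\sum_{a\bmod d}\wh v(a/d)e(-ab/d).
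\end{equation}
The sum of $1/q$ over the multiples of $d$ in $[Q,2Q)$ is $O(1/d)$. Any relative error that is $\lesssim N^{-c\eps}$, with $c>0$ absolute, is acceptable, because $J$ is large.

Splitting $w$ at a power of $G$ closest to $\sqrt N$, Lemma \ref{lem:two} gives
\begin{equation}\label{eq:Sw}
\fS(w,Z)\ll\Xi Z^{2\kappa}\big(Z^{-1/2}+GZ^{1/2}N^{-1/4}\big)\qquad(Z\le2N^{0.496}).
\end{equation}
The second term is $\lesssim N^{-0.001}$. Summing over dyadic $Z\ge D_0$ proves the result when $Q\le N^{0.496}$.

For larger $Q$, the conditions \eqref{eq:setting} hold. Let $w^\sharp=w^{(Y)}$ be given by Theorem \ref{thm:main}. Taking $\beta_m=1$ and suitable unimodular $\gamma_q$, we find that
\[
\sum_{Q\le q<2Q}\Big|\sum_x(w-w^\sharp)(x)1_{q\mid x+b}\Big|\lesssim N^{1-\eps/2500}.
\]
By \eqref{eq:expand}, it remains to bound
\begin{equation}\label{eq:remain}
\sum_{d\le D_0}\frac1d\sideset{}{^*}\sum_a|\wh{w^\sharp}(a/d)-\wh w(a/d)|+\sum_{D_0<d<2Q}\frac1d\sideset{}{^*}\sum_a|\wh{w^\sharp}(a/d)|.
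\end{equation}

For $d\le M^{0.05}$, \eqref{eq:Psihat} gives
\[
\wh{w^\sharp}(a/d)-\wh w(a/d)1_\Gamma(La/d)\lesssim dM^{-0.124}.
\]
These errors contribute $\lesssim M^{-0.024}$ to \eqref{eq:remain}. If $La/d\notin\Gamma$, then $\wh w(a/d)\lesssim\lambda$, so the rest of the first sum is $\lesssim\lambda$. By \eqref{eq:Sw}, the rest of the range $D_0<d\le M^{0.05}$ contributes $O(\Xi D_0^{-1/4})$.

For larger $d$, put $V=N/Y$, so that $LV\lesssim M^{1.86}$. Write
\[
w^\sharp=\sum_{\theta\in\Gamma}\wh\omega_Y(\theta)F_\theta,\qquad F_\theta=w[1,L)\otimes e(\theta\,\cdot)\otimes w[Y,N).
\]
Each $F_\theta$ factors at every power of $G$, and $\|F_\theta\|_2\lesssim(LV)^{\kappa/2}$. For $M^{0.05}\le Z\le N^{0.48}$, Lemma \ref{lem:two} and \eqref{eq:Psi} give
\[
\fS(w^\sharp,Z)\lesssim M^{0.0165}\big(Z^{-1/2}+Z^{1/2}N^{-1/4}\big)\lesssim M^{-0.008}+N^{-0.001}.
\]

Finally we use \eqref{eq:Gal}. Put $K'=Y/L$, and write a frequency as $(i+(i'+t)/K')/L$ with $i$ modulo $L$, $i'$ modulo $K'$ and $t\in[0,1)$. We average $|\wh F_\theta|$ over $i$, then $i'$, then $t$. By Cauchy--Schwarz and Parseval, the first and last factors of $F_\theta$ give $\lesssim L^{(\kappa-1)/2}$ and $\lesssim V^{(\kappa-1)/2}$. The middle factor is a geometric series and gives $\lesssim1/K'$. Hence
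\[
N\int_0^1|\wh{w^\sharp}|\lesssim\Lambda(LV)^{(1+\kappa)/2}\lesssim M^{0.947}.
\]
For $N^{0.48}\le Z\le2Q$, it follows that
\[
\fS(w^\sharp,Z)\lesssim M^{0.947}(Z/N+1/Z)\lesssim M^{-0.05}+N^{-0.001},
\]
since $M\le N^{0.505}$. This completes the bound for \eqref{eq:remain}.
\end{proof}

\subsection{Automatic subsets of invariant sets}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $J$ large in terms of $\eps$. Let $j$ be least with $g^{j(J+1)}\ge X$, so that $X\le GN\ll X$. Put
\[
\delta=\frac{\alpha\log2}{2(J+1)\log g},\qquad D_0=X^\delta.
\]
Then $D_0\le G$ and $2^{-j\alpha}\le X^{-2\delta}$.

Write $n\in E(X)$ as $n=tN+x$ with $0\le x<N$. If $t\ge1$, then $t\in A(G)$ and $x\in\cL_N$. In particular $t$ takes $O(\Omega G^\alpha)$ values. We discard $n$ if $t=0$, if $(t+1)N>X$, if $|tN-b|<2N$, or if $n-b$ is not good. The first three conditions concern $O(1)$ values of $t$. The last places $x$ in a prescribed class modulo some $\ell\mid G$ with $\ell\ge2^j$. By Lemma \ref{lem:count}, we discard $O(\Xi X^{\alpha-2\delta})$ elements.

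A discarded $n\ne b$ contributes at most $X^{o(1)}+O(D_0\log X)$ to the sum in the theorem. The element $n=b$ contributes $O(X^{\alpha-\eps}+D_0\log X)$. These contributions are acceptable.

Fix one of the remaining $t$. Take a deterministic automaton for $E$, and specify its states at the boundaries of the $J$ blocks of $x$. This splits the surviving $x$ into $O(1)$ sets, each of which is a product of conditions on single blocks. The condition that $n-b$ be good involves only the lowest block. So $N^\kappa$ times the indicator of each nonempty piece is a product weight.

We have $n-b=x+b'$ with $b'=tN-b$ and $2N\le|b'|\le2GN$. If $b'<0$, replace $x$ by $N-1-x$ and $b'$ by $1-N-b'$. This changes the sign of $x+b'$ and replaces each digit $d$ by $g-1-d$. It yields another subshift with the same $\alpha$ and $\Omega$. In either case $N\le b'\le2GN$, and the weight has good support.

For large $J$ we have $X^{\alpha-\eps}\le N^{\alpha-\eps/2}/2$. Apply Proposition \ref{prop:typeI}, with $\eps/2$ in place of $\eps$, to each dyadic range of $q$. Summing over $t$ gives the bound $\Xi G^\alpha N^\alpha D_0^{-1/4}\ll X^{\alpha-\delta/5}$.
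\end{proof}

\subsection{Integers with missing digits}

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Theorem \ref{thmB} with $E=\cC$ and $A=\cC\cup\{0\}$, for which $\Omega=1$. The term $d=1$ gives $|\cC(X)|/q$. The other terms contribute
\[
\ll\log X\sum_{\substack{1<d\le X^\delta\\ \gcd(d,g\Delta)=1}}\frac1d\sideset{}{^*}\sum_{a\bmod d}\Big|\sum_{n\in\cC(X)}e(an/d)\Big|.
\]
The set $\cC(X)$ is a disjoint union of $O(\log X)$ translates of sets $\cL_K$ with $K\le X$. Those with $K\le\sqrt X$ contribute $O(X^{\alpha/2+\delta}\log^2X)$.

For $K>\sqrt X$, the weight $\nu=K^\kappa1_{\cL_K}$ is a product of two weights of size $\gg X^{1/4}$. Lemma \ref{lem:two} gives $\fS(\nu,Z)\ll(\log X)^{O(1)}Z^{-1/4}$ for $Z\le X^\delta$. This handles $d>\exp(c_1\sqrt{\log X})$, for any fixed $c_1>0$.

For smaller $d$ we use the standard argument, as in \cite{EMS,Kon}. Since $\Delta$ is an integer combination of differences of digits, there is $c_2>0$ with $|\E_{u\in\cD}e(u\theta)|\le1-c_2\|\Delta\theta\|^2$ for all $\theta$. We have $\|\Delta g^ia/d\|\ge1/d$ for all $i$, and multiplication by $g$ multiplies this distance by $g$ while it is below $1/(2g)$. So it is at least $1/(2g)$ once in every $O(\log d)$ consecutive values of $i$. Hence $\wh\nu(a/d)\ll\exp(-c_3\log X/\log d)$ for some $c_3>0$. This suffices if $c_1$ is small enough.
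\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
(1) Take $b=0$ and $X=(2Q)^{1/(\alpha-\eps)}$ in Theorem \ref{thmA}. A modulus $q\in[Q,2Q)$ coprime to $g\Delta$ with no positive multiple in $\cC(X)$ contributes $\gg|\cC(X)|/Q$. So there are $o(Q)$ such moduli. Conversely, the positive elements of $\cC(Q^{1/\alpha-\eps})$ have $Q^{1-\alpha\eps+o(1)}$ divisors in total.

(2) A positive $n<X$ has at most one prime factor above $X^{1/2}$. Sum the count in Theorem \ref{thmA}, with $b=0$, over the primes in $(X^u,X^v]$, and apply Mertens' theorem.
\end{proof}

Our argument needs $\kappa$ to be small, because the loss $M^{O(\kappa)}$ in Proposition \ref{prop:reduce} must be recovered on a single window. It also needs $b$ to be independent of $q$. We know of no obstruction to removing either restriction.

\begin{question}
Does every missing digits set have level of distribution $\alpha$? Does \eqref{eq:level} hold at this level with a maximum over $b$ inside the sum?
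\end{question}

\end{document}
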